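\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\iso}{\operatorname{Iso}}
\newcommand{\pack}{\operatorname{pack}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\title{Collapsed symmetries and nilpotent covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed $n$-manifold with $\sec\geq-1$ and diameter at most $\varepsilon(n)$ has a cover of degree at most $C(n)$ that is a nilpotent space. This answers a question of Kapovitch--Petrunin--Tuschmann.

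The proof works for Alexandrov spaces. It also gives a version for spaces of bounded diameter, and shows that the isometry group of such a space has a subgroup of bounded index acting nilpotently on integral homology. No lower volume bound is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of what is known about isometry groups and fundamental groups under a lower curvature bound comes from equivariant Gromov--Hausdorff convergence \cite{FY92,KPT10,KW}. This paper concerns the way these groups act on the topology of the space, particularly when the space is collapsed.

Let $\A_n$ be the class of complete Alexandrov spaces of curvature $\geq-1$ and dimension $\leq n$. A group $G$ acts \emph{nilpotently} on an abelian group $V$ if $I(G)^kV=0$ for some $k$, where $I(G)\subset\Z[G]$ is the augmentation ideal. A connected space is \emph{nilpotent} if its fundamental group is nilpotent and acts nilpotently on each higher homotopy group. The following is known.
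\begin{enumerate}
\item Suppose $(X_i,G_i)\xrightarrow{eGH}(X,G)$ without collapse, with $X_i\in\A_n$ and $X$ compact. Then $G_i$ eventually embeds in $G$, by Mazur--Rong--Wang \cite{MRW} and Harvey \cite{Har}. Together with Perelman's stability theorem, this shows that a subgroup of $G_i$ of bounded index acts trivially on $H_*(X_i;\Z)$.
\item N\'u\~nez-Zimbr\'on--Santos-Rodr\'iguez--Zamora \cite{NSZ} proved that $\dim G\geq\limsup\dim G_i$ under non-collapsed convergence even when $X$ is not compact. In the presence of collapse they isolate a maximal \emph{small} subgroup of $G_i$, which disappears in the limit.
\item If $X\in\A_n$ has small diameter, then $\pi_1(X)$ has a nilpotent subgroup of index $\leq C(n)$. Fukaya--Yamaguchi \cite{FY92} proved this for manifolds without the bound on the index. The bound is due to Kapovitch--Petrunin--Tuschmann \cite{KPT10}; see \cite{KW,XY,DSZZ} for extensions.
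\item Every almost non-negatively curved closed manifold has a finite cover that is a nilpotent space \cite[Theorem A]{KPT10}. The degree of the cover obtained there depends on the manifold. Wiemeler \cite{Wie} recently obtained uniform statements for manifolds with suitable continuous torus actions.
\end{enumerate}

Two questions arise, the first of which was posed in \cite{KPT10}:
\begin{itemize}
\item Can the degree of the cover in (4) be bounded in terms of the dimension?
\item What remains of the conclusion about homology in (1) when the sequence collapses?
\end{itemize}
In both, the difficulty is torsion. Gromov's Betti number estimate \cite{Gro81} bounds the rank of the homology, and hence the order of any finite group acting faithfully on its free part. But the torsion can be arbitrarily large, and even $\Z/q$ has automorphisms of order $q-1$ when $q$ is prime. Our first theorem answers the first question.

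\begin{mainthm}\label{thm:cover}
For each $n$ there are $\varepsilon,C>0$ such that every $X\in\A_n$ with $\diam X\leq\varepsilon$ has a normal cover of degree at most $C$ that is a nilpotent space.
\end{mainthm}

After rescaling, this applies to closed $n$-manifolds with $\sec\cdot\diam^2\geq-\varepsilon^2$, and in particular to all non-negatively curved ones.

Kapovitch--Wilking \cite{KW} showed that with bounded diameter there are only finitely many fundamental groups modulo normal nilpotent subgroups. Under a sectional curvature bound, the subgroup can be chosen to act nilpotently on all homotopy groups.

\begin{mainthm}\label{thm:bounded}
For each $n$ and $D>0$ there is a finite list of finitely presented groups with the following property. Every $X\in\A_n$ with $\diam X\leq D$ has a normal cover that is a nilpotent space and whose deck group is in the list.
\end{mainthm}

The next theorem answers the second question.

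\begin{mainthm}\label{thm:iso}
For each $n$ and $D>0$ there is $C$ such that if $X\in\A_n$ and $\diam X\leq D$, then $\iso(X)$ has a normal subgroup of index at most $C$ acting nilpotently on $H_*(X;\Z)$.
\end{mainthm}

In none of these statements can a nilpotent action be replaced by a trivial one (see Section \ref{sec:examples}).

\subsection{Small subgroups}
We say that a group $N\leq\iso(X)$ is \emph{$\eta$-generated} if for every $x\in X$ it is generated by $\{g\in N\mid d(gx,x)\leq\eta\}$. The generating set may depend on $x$. Theorems \ref{thm:cover} and \ref{thm:bounded} are deduced from the following result, in which $X$ need not be compact.

\begin{Thm}\label{thm:small}
For all $n$ and $s$ there are $\eta_s,C_s>0$ with the following property. Let $X\in\A_n$, and let $N\leq\iso(X)$ be a discrete $\eta_s$-generated group that acts freely and is nilpotent of class $\leq s$. Then a subgroup of $N$ of index at most $C_s$ acts nilpotently on $H_*(X;\Z)$.
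\end{Thm}

\subsection{Almost short maps}
All of the above rests on a single polynomial identity. We only need it for isometries, but its proof forces us to work with Lipschitz maps.

\begin{mainthm}\label{thm:identity}
For each $n$ and $D>0$ there are $\varepsilon>0$ and $c\in\mathbb N$ with the following property. If $X\in\A_n$ and $f:X\to X$ is $(1+\varepsilon)$-Lipschitz, then
\[ f_*^{\,c}\,(f_*^{\,c}-1)^c=0\quad\text{on } H_*(X;\Z) \]
provided that either $\diam X\leq D$, or $d(fx,x)\leq\varepsilon$ for all $x\in X$. In the second case $\varepsilon$ and $c$ depend only on $n$.
\end{mainthm}

\begin{Rem}
Fukaya--Yamaguchi conjectured that the fundamental group of a non-negatively curved $n$-manifold has an \emph{abelian} subgroup of index $\leq C(n)$. Our results do not settle that conjecture; see \cite{KPT18,Wie} for progress on it.
\end{Rem}

\subsection{Outline}
To prove Theorem \ref{thm:identity} we pass to a limit, where $f$ becomes a $1$-Lipschitz map. A power of this map almost fixes every point of its attractor. By a Mayer--Vietoris argument, it suffices to prove an identity near each of these points. There we compose with a gradient flow for a short time. This changes neither the homotopy class of the map nor the limit of its Lipschitz constant, and it produces a self-map of a much smaller set that carries all the local homology. We then blow up this set and repeat. Each blow-up increases a packing number that is bounded in terms of $n$, so the process ends.

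Several ingredients are adapted from earlier work. The nested covers of Lemma \ref{lem:glue} and the choice of an incompressible scale come from Gromov \cite{Gro81}. Induction over blow-up limits at such scales is used by Yamaguchi \cite{Yam}. Composing isometries with gradient flows is an idea of \cite{KPT10}, where the blow-ups are taken at regular points. Here the map is followed into the singular points as well, which is what gives uniform control on all of the homology.

Section \ref{sec:applications} states two applications and Section \ref{sec:examples} contains examples. Section \ref{sec:prelims} collects background. Section \ref{sec:glue} contains the Mayer--Vietoris argument, and Section \ref{sec:blowup} the proof of Theorem \ref{thm:identity}. Theorem \ref{thm:small} is proved in Section \ref{sec:small}, Theorems \ref{thm:cover}--\ref{thm:iso} in Section \ref{sec:main}, and the applications in Section \ref{sec:app-proofs}.

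\section{Applications}\label{sec:applications}

Chen \cite{Che} proved that the Morse--Novikov cohomology of an almost non-negatively curved manifold vanishes for every non-zero class in $H^1(M;\mathbb R)$. Theorem \ref{thm:identity} gives a vanishing theorem for characters with values in any field.

\begin{Cor}\label{cor:twisted}
For each $n$ there are $\varepsilon>0$ and $c\in\mathbb N$ with the following property. Let $X\in\A_n$ with $\diam X\leq\varepsilon$, let $\F$ be a field, and let $\chi:\pi_1(X)\to\F^\times$ be a homomorphism with $\chi^c\neq1$. Then $H_*(X;\F_\chi)=0$.
\end{Cor}

Nilpotent spaces are well suited to localization, and we record a first consequence.

\begin{Cor}\label{cor:local}
Let $X$ be as in Theorem \ref{thm:cover}, and let $X'\to X$ be the cover given there. Then all homotopy groups of $X$ are finitely generated. If $\pi_1(X')$ has finite order $k$, then the universal cover $\tilde X\to X'$ induces an isomorphism on homology with coefficients in $\Z[1/k]$.
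\end{Cor}

\section{Examples}\label{sec:examples}

The first two examples show that the actions in the main theorems need not become trivial.

\begin{Exa}
The mapping torus of $(g,h)\mapsto(g,gh)$ on $\mathbb S^3\times\mathbb S^3$ is a principal $\mathbb S^3$-bundle over $\mathbb S^1\times\mathbb S^3$, so it is almost non-negatively curved \cite{FY92}. Its fundamental group $\Z$ acts on $\pi_3=\Z^2$ by a unipotent matrix of infinite order.
\end{Exa}

\begin{Exa}
Let $H$ be $\mathbb R^3$ with the product $(x,y,z)(x',y',z')=(x+x',y+y',z+z'+xy')$, and let $\Gamma_k=\Z\times\Z\times\frac1k\Z$. For a suitable left-invariant metric, all the manifolds $M_k=\Gamma_k\backslash H$ have $|\sec|\leq1$ and diameter at most any prescribed $\varepsilon>0$. The element $(1/k,0,0)$ normalizes $\Gamma_k$, conjugating $(x,y,z)$ to $(x,y,z+y/k)$. The resulting isometry acts on $H_1(M_k;\Z)=\Z^2\oplus\Z/k$ by a unipotent automorphism of order $k$.
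\end{Exa}

The next example shows that $c$ must grow with $n$, because of torsion alone.

\begin{Exa}
Let $q$ be a prime and let $a\in(\Z/q)^\times$ have order $m\geq2$. Cyclic permutation of the coordinates is an isometry of the lens space $L(q;1,a,\ldots,a^{m-1})$ of dimension $2m-1$. It acts on $H_1=\Z/q$ as multiplication by $a^{\pm1}$. Hence $m$ divides the constant $c$ of Theorem \ref{thm:identity} in this dimension.
\end{Exa}

The last example concerns the hypotheses.

\begin{Exa}
An Anosov automorphism of a small flat torus shows that Theorem \ref{thm:identity} needs a Lipschitz constant close to $1$. Its mapping torus shows that the cover in Theorem \ref{thm:bounded} cannot always be finite.

A lower Ricci bound does not suffice for Theorem \ref{thm:iso}. Sha--Yang \cite{SY} obtain positive Ricci curvature on $\#_k(\mathbb S^2\times\mathbb S^3)$ by performing congruent, rotationally symmetric surgeries along the circles over $k+1$ points of $\mathbb S^4$ in $\mathbb S^1\times\mathbb S^4$. If the points form a regular polygon, there is an isometry of order $k+1$ acting faithfully on $H_3=\Z^k$.
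\end{Exa}

\section{Preliminaries}\label{sec:prelims}

\subsection{Notation}
Open and closed balls are denoted by $B_r(x)$ and $\overline B_r(x)$, and $B_r(S)$ is the open $r$-neighborhood of a set $S$. Homology is singular, with integer coefficients unless others are indicated.

Let $\cP$ be the set of monic integer polynomials each of whose roots is $0$ or a root of unity. It is closed under products and under the substitutions $t\mapsto t^b$, $b\geq1$. Each element of $\cP$ divides
\[ P_i(t):=t^{i!}(t^{i!}-1)^{i!} \]
for all large $i$.

\subsection{Alexandrov spaces}
We refer to \cite{BGP,AKP} for the basic theory. The pointed spaces in $\A_n$ form a compact set in the pointed Gromov--Hausdorff topology. Spaces in $\A_n$ are locally contractible \cite{Per}. They have the homotopy type of CW complexes, their homology vanishes above degree $n$, and it is finitely generated if the space is compact. Their isometry groups are Lie groups \cite{FY94}. The total Betti number of $X\in\A_n$ over any field is bounded in terms of $n$ and $\diam X$ \cite{Gro81,Yam}.

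We write $\tilde\angle(a\,q\,b)$ for the comparison angle at $q$ in the hyperbolic plane.

\begin{Def}
For $q\in X$, let $\pack(q)$ be the largest number of points of $X\setminus\{q\}$ whose pairwise comparison angles at $q$ all exceed $\pi/4$.
\end{Def}

Such points determine $\pi/4$-separated directions at $q$, so $\pack(q)$ is bounded in terms of $n$. It vanishes only if $X$ is a point.

\subsection{Gradient flows}
On a region at distance $\geq\rho$ from a point $a$, the function $d(a,\cdot)$ is $\coth(\rho)$-concave. A minimum of finitely many $\lambda$-concave functions is $\lambda$-concave. We use the following facts from \cite{Pet07,AKP}.

\begin{Thm}\label{thm:flow}
A $1$-Lipschitz, $\lambda$-concave function $h$ on an open subset of $X\in\A_n$ has a continuous gradient flow $\Phi^t$, $t\geq0$, defined as long as the trajectories stay in that subset. Trajectories have speed $\leq1$, and $h$ has right derivative $|\nabla h|^2$ along them. Moreover,
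\[ |\nabla h|(w)\geq\frac{h(x)-h(w)}{d(x,w)}-\frac\lambda2\,d(x,w),\qquad d(\Phi^tw,\Phi^tw')\leq e^{\lambda t}d(w,w'), \]
provided the geodesics joining the points involved stay in the subset.
\end{Thm}

\subsection{Generators}

\begin{Lem}[Gromov \cite{Gro78}]\label{lem:short}
Let $X\in\A_n$, $p\in X$ and $\eta\leq D$. Let $G\leq\iso(X)$ be closed, and let $H\leq G$ be an open subgroup containing the stabilizer of $p$. If $G$ is generated by $H$ and the elements moving $p$ by at most $\eta$, then it is generated by $H$ and at most $m(n,D)$ of these elements.
\end{Lem}

\begin{proof}
Choose $g_l\notin\langle H,g_1,\ldots,g_{l-1}\rangle$ minimizing $d(g_lp,p)$, for as long as this is possible. For $j<l$ one has
\[ 0<d(g_jp,p)\leq d(g_lp,p)\leq\min\{\eta,\,d(g_jp,g_lp)\}. \]
So the angles $\tilde\angle(g_jp\,p\,g_lp)$ are bounded below in terms of $D$, which bounds the number of steps.
\end{proof}

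We will use two elementary facts. By Schreier's lemma, a subgroup of index $k$ in an $\eta$-generated group is $2k\eta$-generated. Also, in a group with $m$ generators, the intersection of all subgroups of index $\leq k$ is a characteristic subgroup whose index is bounded in terms of $m$ and $k$.

\begin{Thm}[Margulis lemma]\label{thm:margulis}
For each $n$ there are $\varepsilon_M,C_M>0$ such that for $X\in\A_n$ and $p\in X$, the subgroup of $\pi_1(X,p)$ generated by loops of length $\leq\varepsilon_M$ has a nilpotent subgroup of class $\leq n$ and index $\leq C_M$.
\end{Thm}

See \cite{KPT10,KW} for manifolds and \cite{XY} for Alexandrov spaces. It is also a special case of the version for RCD spaces in \cite{DSZZ}.

\subsection{Nilpotent actions}
Modules on which a given group acts nilpotently are closed under submodules, quotients and extensions.

\begin{Thm}[{\cite[II.2.18--II.2.19]{HMR}}]\label{thm:hmr}
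A connected space $Y$ of the homotopy type of a CW complex is nilpotent if and only if $\pi_1(Y)$ is nilpotent and acts nilpotently on each homology group of the universal cover.
\end{Thm}

\begin{Lem}\label{lem:ascent}
Let $N$ be a group of deck transformations of a covering with total space $X\in\A_n$, and let $A\leq N$ be central. If $A$ acts nilpotently on $H_*(X)$ and $N$ acts nilpotently on $H_*(X/A)$, then $N$ acts nilpotently on $H_*(X)$.
\end{Lem}

\begin{proof}
The spectral sequence $E^2_{j,k}=H_j(A;H_k(X))\Rightarrow H_{j+k}(X/A)$ is one of $N$-modules. As $A$ is central, $N$ acts on $E^2_{j,k}$ only through the coefficients.

Assume inductively that $N$ acts nilpotently on $H_{k'}(X)$ for all $k'<k$, and hence on the rows below the $k$-th. Put $V=H_k(X)$. The module $E^2_{0,k}=V/I(A)V$ is an iterated extension of $E^\infty_{0,k}\subset H_k(X/A)$ by subquotients of lower rows. So $I(N)^aV\subset I(A)V$ for some $a$. Centrality gives $I(N)^{ab}V\subset I(A)^bV$, which vanishes for large $b$.
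\end{proof}

\section{From local to global identities}\label{sec:glue}

We fix $n$ from now on.

\begin{Def}
An \emph{operator} on $X$ is a finite formal sum $T=\sum c_jf_j$, where $c_j\in\Z$ and the $f_j$ are continuous maps from subsets of $X$ to $X$. We say that $T$ \emph{kills $A$ in $B$} if each $f_j$ is defined on $A$ and maps it into $B$, and
\[ \sum c_j(f_j)_*:H_k(A)\to H_k(B) \]
is zero for all $k\leq n$. For a polynomial $P$ of degree $d$, the terms of the operator $P(f)$ are all of $f^0,\ldots,f^d$, including those with coefficient zero.
\end{Def}

\begin{Lem}\label{lem:multiple}
Given $d\in\mathbb N$ and $r>0$, there is $\varepsilon>0$ with the following property. Let $f:B_{10r}(q)\to X$ be $(1+\varepsilon)$-Lipschitz with $d(fq,q)\leq\varepsilon$, and let $r\leq s\leq5r$. Then $f^j(B_s(q))\subset B_{s+r}(q)$ for $j\leq d$. If $P(f)$ kills $B_r(q)$ in $B_s(q)$, then $Q(f)$ kills $B_r(q)$ in $B_{s+r}(q)$ for every multiple $Q\in\Z[t]$ of $P$ of degree $\leq d$.
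\end{Lem}

\begin{proof}
The first claim follows from $d(f^jx,q)\leq(1+\varepsilon)^j(d(x,q)+j\varepsilon)$. For the second, write $Q=RP$ and compose $P(f)$ with $R(f):H_k(B_s(q))\to H_k(B_{s+r}(q))$.
\end{proof}

The following is a variant of the covering lemma of \cite{Gro81}.

\begin{Lem}\label{lem:glue}
Let $\rho$ be a continuous pseudometric on $X$, with open balls $B^\rho$, and let $\Lambda\geq1$. Given any family of points $x_\alpha$ and radii $r_\alpha>0$, set
\[ r_\alpha^l:=(\Lambda+2)^lr_\alpha,\qquad U_\alpha^l:=B^\rho_{r_\alpha^l}(x_\alpha),\qquad U^l:=\bigcup_\alpha U^l_\alpha. \]
Let $T_0,\ldots,T_n$ be operators such that $T_l$ kills $U^l_\alpha$ in $B^\rho_{\Lambda r^l_\alpha}(x_\alpha)$ for all $\alpha$ and $l$. Then $T_n\cdots T_0$ kills $U^0$ in $U^{n+1}$.
\end{Lem}

\begin{proof}
For a finite set $\sigma$ of indices put $U^l_\sigma=\bigcap_{\beta\in\sigma}U^l_\beta$. Suppose this set is not empty, and let $\alpha\in\sigma$ have the smallest radius. Then $\rho(x_\alpha,x_\beta)<2r^l_\beta$ for $\beta\in\sigma$, so
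\[ U^l_\sigma\subset U^l_\alpha\subset B^\rho_{\Lambda r_\alpha^l}(x_\alpha)\subset U^{l+1}_\sigma. \]
Hence $T_l$ kills $U^l_\sigma$ in $U^{l+1}_\sigma$.

The Mayer--Vietoris double complex $\bigoplus_{|\sigma|=j+1}C_k(U^l_\sigma)$ computes $H_*(U^l)$. It induces a filtration
\[ 0=F_{-1}\subset F_0\subset\cdots\subset F_m=H_m(U^l). \]
The operator $T_l$ maps the $l$-th double complex to the $(l+1)$-st, and it is zero on $E^1_{j,k}=\bigoplus H_k(U^l_\sigma)$ for $k\leq n$. So it is zero on $E^\infty_{j,k}$ for $k\leq n$, and for $m\leq n$ it maps $F_jH_m(U^l)$ into $F_{j-1}H_m(U^{l+1})$. A composition of $n+1$ such maps vanishes.
\end{proof}

\section{Blowing up almost short maps}\label{sec:blowup}

In this section we prove Theorem \ref{thm:identity}. For $m\geq0$ consider the following two statements, one local and one global.

\medskip
\noindent\textbf{(L$_m$)} Let $X\in\A_n$ and $q\in X$ with $\pack(q)\geq m$. There is $r_0>0$ such that for each $r\in(0,r_0]$ there are $\varepsilon>0$ and $P\in\cP$ with the following property. Let $X'\in\A_n$, let $(X',q')$ be $\varepsilon$-close to $(X,q)$ in the pointed Gromov--Hausdorff distance, and let $f:B_{10r}(q')\to X'$ be $(1+\varepsilon)$-Lipschitz with $d(fq',q')\leq\varepsilon$. Then $P(f)$ kills $B_r(q')$ in $B_{5r}(q')$.

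\medskip
\noindent\textbf{(G$_m$)} Let $(X_i,p_i)\to(Y,y_0)$ in $\A_n$, and suppose $\pack(y)\geq m$ for all $y\in\overline B_R(y_0)$. Let $g_i:B_{R_i}(p_i)\to X_i$ be $(1+o(1))$-Lipschitz, where $R_i\to\infty$. Let $K_i\subset\overline B_R(p_i)$ be non-empty sets with $g_i(K_i)\subset K_i$. Then there is $P\in\cP$ such that $P(g_i)$ kills $K_i$ in $B_{R+1}(p_i)$ for infinitely many $i$.

\begin{Lem}\label{lem:LG}
(L$_m$) implies (G$_m$).
\end{Lem}

\begin{proof}
After passing to a subsequence, the sets $K_i$ converge to a compact set $K\subset\overline B_R(y_0)$, and the maps $g_i$ converge to a $1$-Lipschitz map $g:Y\to Y$ with $g(K)\subset K$. The set $A=\bigcap_jg^j(K)$ is non-empty and compact, and $g(A)=A$. A surjective $1$-Lipschitz self-map of a compact metric space is an isometry. Hence some positive powers of $g|_A$ are arbitrarily close to the identity.

Cover $A$ by finitely many balls $B_{r_\alpha}(q_\alpha)$ with $q_\alpha\in A$ and
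\[ 8^{n+1}r_\alpha\leq\min\{1/2,\,r_0(q_\alpha)\}. \]
Apply (L$_m$) at each $q_\alpha$ with each of the radii $r=8^lr_\alpha$, $0\leq l\leq n$. Let $P$ be the product of the resulting polynomials. Let $\varepsilon$ be smaller than the resulting constants, and than those of Lemma \ref{lem:multiple} for $\deg P$ and these radii.

Choose $b\geq1$ with $d(g^bq_\alpha,q_\alpha)<\varepsilon$ for all $\alpha$, and choose $q_{\alpha,i}\in X_i$ converging to $q_\alpha$. For large $i$, the operator $P(g_i^b)$ kills $B_r(q_{\alpha,i})$ in $B_{6r}(q_{\alpha,i})$ for each of the radii $r=8^lr_\alpha$. By Lemma \ref{lem:glue} with $\Lambda=6$, the operator $P(g_i^b)^{n+1}$ kills
\[ U_i:=\bigcup_\alpha B_{r_\alpha}(q_{\alpha,i}) \]
in $B_{R+1}(p_i)$.

Finally, $g^a(K)\subset\bigcup_\alpha B_{r_\alpha}(q_\alpha)$ for some $a$, so $g_i^a(K_i)\subset U_i$ for large $i$. The polynomial $t^aP(t^b)^{n+1}$ has the required property.
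\end{proof}

\begin{Lem}\label{lem:GL}
(G$_{m+1}$) implies the conclusion of (L$_m$) at every point $q$ with $\pack(q)=m$.
\end{Lem}

\begin{proof}
Assume first that $m\geq1$. Choose $a_1,\ldots,a_m\in X\setminus\{q\}$ with $\tilde\angle(a_\alpha\,q\,a_\beta)>\pi/4$ for $\alpha\neq\beta$. By maximality, each $w\neq q$ satisfies $\tilde\angle(a_\alpha\,q\,w)\leq\pi/4$ for some $\alpha$. Since $\cos(\pi/4)>2/3$, for small $r_0$ we get
\begin{equation}\label{eq:sharp}
\min_\alpha\big(d(a_\alpha,w)-d(a_\alpha,q)\big)\leq-\tfrac23\,d(q,w)\qquad\text{for } w\in\overline B_{5r_0}(q).
\end{equation}
Let $\rho=\min_\alpha d(a_\alpha,q)$ and $\lambda=\coth(\rho/2)$. We also require $30r_0<\rho$ and $10\lambda r_0\leq1$.

Fix $r\leq r_0$ and suppose that no pair $(\varepsilon,P)$ works. Choose $\varepsilon_i\to0$ so that Lemma \ref{lem:multiple} holds with $\varepsilon_i$ for $d=\deg P_i$. Then there are pointed spaces $(X_i,q_i)\to(X,q)$ and $(1+\varepsilon_i)$-Lipschitz maps $f_i:B_{10r}(q_i)\to X_i$ with $d(f_iq_i,q_i)\leq\varepsilon_i$, such that $P_i(f_i)$ does not kill $B_r(q_i)$ in $B_{5r}(q_i)$. By Lemma \ref{lem:multiple}, we reach a contradiction once we find a fixed $P\in\cP$ such that
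\begin{equation}\label{eq:goal}
P(f_i)\text{ kills }B_r(q_i)\text{ in }B_{4r}(q_i)\text{ for infinitely many }i.
\end{equation}
Throughout, $i$ is assumed to be large.

\medskip
\noindent\textbf{Step 1: choice of a center and a scale.}
Choose $a_\alpha^i\in X_i$ converging to $a_\alpha$. For $x\in\overline B_r(q_i)$ define
\begin{align*}
h_x(w)&:=\min_\alpha\big(d(a^i_\alpha,w)-d(a^i_\alpha,x)\big),\\
\delta(x)&:=\max\big\{d(x,w)\ \big|\ w\in\overline B_{5r}(x),\ h_x(w)\geq-\tfrac12d(x,w)\big\}.
\end{align*}
By \eqref{eq:sharp}, $\delta(y_i)\to0$ whenever $y_i\to q$.

By local contractibility and compactness, there are $\tau_i\in(0,1/i)$ such that the inclusion $B_{5\tau_i}(x)\to B_{2r}(q_i)$ is null-homotopic for every $x\in\overline B_r(q_i)$. Put $\delta^+=\max\{\delta,\tau_i\}$.

Start at $x=q_i$. If there is $y$ with $d(x,y)\leq10\delta^+(x)$ and $\delta^+(y)<\delta^+(x)/2$, replace $x$ by $y$ and repeat. The process stops because $\delta^+\geq\tau_i$, and the total distance travelled is at most $20\delta^+(q_i)\to0$. We obtain points $x_i\to q$ and numbers $\delta_i:=\delta^+(x_i)\to0$ such that
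\begin{equation}\label{eq:pick}
\delta^+(y)\geq\delta_i/2\qquad\text{for all }y\in\overline B_{10\delta_i}(x_i).
\end{equation}

\medskip
\noindent\textbf{Step 2: the flow.}
The function $h:=h_{x_i}$ is $1$-Lipschitz, vanishes at $x_i$, and is $\lambda$-concave on $B_{10r}(x_i)$. The definition of $\delta$ and Theorem \ref{thm:flow} give
\begin{equation}\label{eq:gradient}
h(w)<-\tfrac12d(x_i,w)\quad\text{and}\quad|\nabla h|(w)\geq\tfrac14\qquad\text{if }\delta_i<d(x_i,w)\leq5r.
\end{equation}
Set $K_i:=\{w\in\overline B_{5r}(x_i)\mid h(w)\geq-\delta_i\}$. Then
\[ \overline B_{\delta_i}(x_i)\subset K_i\subset\overline B_{2\delta_i}(x_i). \]

Let $\Phi^t$ be the gradient flow of $h$, and let $d(x_i,w)\leq s\leq2r$. Along the trajectory of $w$ we have $h\geq-s$. By \eqref{eq:gradient}, the trajectory stays within distance $\max\{\delta_i,2s\}$ of $x_i$, so it is defined for all time. Outside $K_i$ the function $h$ is negative and increases at rate at least $1/16$, and a trajectory that enters $K_i$ stays there. Hence
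\begin{equation}\label{eq:enter}
\Phi^t\big(\overline B_s(x_i)\big)\subset K_i\qquad\text{for } s\leq2r,\ t\geq16s.
\end{equation}
In addition, $\Phi^t$ is $e^{\lambda t}$-Lipschitz on $\overline B_{2r}(x_i)$.

Let $s_i=\max_{w\in K_i}d(x_i,f_iw)$ and $t_i=16s_i$. Both tend to $0$. Define
\[ g_i:=\Phi^{t_i}\circ f_i:B_r(q_i)\to X_i. \]
These maps are $(1+o(1))$-Lipschitz, and $g_i(K_i)\subset K_i$ by \eqref{eq:enter}.

\medskip
\noindent\textbf{Step 3: the blow-up.}
We claim that for some $P\in\cP$,
\begin{equation}\label{eq:claim}
P(g_i)\text{ kills }K_i\text{ in }B_{2r}(q_i)\text{ for infinitely many }i.
\end{equation}
If $\delta_i\leq2\tau_i$ for infinitely many $i$, then for these $i$ the inclusion of $K_i$ in the path-connected set $B_{2r}(q_i)$ is null-homotopic, and $P=t-1$ works. So assume $\delta_i>2\tau_i$, and pass to a subsequence along which
\[ (\delta_i^{-1}X_i,x_i)\to(Y,y_0). \]

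Let $y\in\overline B_2(y_0)$ be the limit of points $y_i$. By \eqref{eq:pick} we have $\delta(y_i)\geq\delta_i/2$. Choose $w_i$ realizing $\delta(y_i)$. In the original scale $y_i\to q$, so $d(y_i,w_i)\to0$. Moreover,
\[ d(a^i_\alpha,w_i)\geq d(a^i_\alpha,y_i)-\tfrac12d(y_i,w_i)\qquad\text{for every }\alpha. \]
It follows that $\liminf_i\tilde\angle(a^i_\alpha\,y_i\,w_i)\geq\pi/3$. So there is $\theta>\pi/4$ such that the $m+1$ points $a_1^i,\ldots,a_m^i,w_i$ have pairwise comparison angles at least $\theta$ at $y_i$.

For $0<u\leq1/2$, take the points at distance $u\delta_i$ from $y_i$ on geodesics to these $m+1$ points. By monotonicity of comparison angles, they subconverge to $m+1$ points of $Y$ at distance $u$ from $y$ whose pairwise Euclidean comparison angles are at least $\theta$. For small $u$, their hyperbolic comparison angles exceed $\pi/4$. Thus $\pack(y)\geq m+1$.

Rescaling does not change the Lipschitz constant of $g_i$, and the domain of $g_i$ contains a ball about $x_i$ whose rescaled radius tends to infinity. Statement (G$_{m+1}$) with $R=2$ now gives \eqref{eq:claim}.

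\medskip
\noindent\textbf{Step 4: return to $f_i$.}
For fixed $j$, the maps $(\Phi^{\sigma t_i}\circ f_i)^j$, $\sigma\in[0,1]$, send $K_i$ into $B_{o(1)}(q_i)$. They form a homotopy from $f_i^j|_{K_i}$ to $g_i^j|_{K_i}$. Hence \eqref{eq:claim} also holds with $f_i$ in place of $g_i$.

By Step 2, the flow deforms $B_r(q_i)$ into $K_i$ within $B_{3r}(q_i)$. So every homology class of $B_r(q_i)$ is homologous in $B_{3r}(q_i)$ to a class of $K_i$. Since $f_i^j(B_{3r}(q_i))\subset B_{4r}(q_i)$ for $j\leq\deg P$, we obtain \eqref{eq:goal}.

\medskip
It remains to treat $m=0$, where $X$ is a point. Take $r_0=1$ and argue by contradiction as above. Now $\delta_i:=\diam X_i\to0$. If $\delta_i=0$ infinitely often, then \eqref{eq:goal} holds with $P=t-1$. Otherwise $\delta_i^{-1}X_i$ subconverges to a space of diameter $1$, and \eqref{eq:goal} follows from (G$_1$) with $K_i=X_i$, $g_i=f_i$ and $R=1$.
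\end{proof}

Since packing numbers are bounded, (L$_m$) is vacuous for large $m$. By Lemmas \ref{lem:LG} and \ref{lem:GL} and downward induction, (L$_0$) and (G$_0$) hold. We now make the former uniform.

\begin{Pro}\label{pro:uniform}
There are $\varepsilon_0>0$ and $Q\in\cP$, depending only on $n$, with the following property. Let $X\in\A_n$, $S\subset X$ and $0<\ell\leq1$. If $f:X\to X$ is $(1+\varepsilon_0)$-Lipschitz and $d(fx,x)\leq\varepsilon_0\ell$ for all $x\in S$, then $Q(f)$ kills $S$ in $B_\ell(S)$.
\end{Pro}

\begin{proof}
Enlarging the metric preserves $\A_n$, so we may assume $\ell=1$. For each pointed space $(Y,q)$ in $\A_n$ choose $r>0$ with $8^{n+1}r\leq\min\{1,r_0(q)\}$. Apply (L$_0$) with the radii $8^lr$, $0\leq l\leq n$. This gives $n+1$ polynomials and a neighborhood of $(Y,q)$ on which all $n+1$ conclusions hold. Finitely many such neighborhoods cover all pointed spaces in $\A_n$.

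Let $P$ be the product of the finitely many polynomials involved. Let $\varepsilon_0$ be smaller than the corresponding constants in (L$_0$), and than those in Lemma \ref{lem:multiple} for $\deg P$. Then each $x\in S$ has a radius $r_x\leq8^{-n-1}$ such that $P(f)$ kills $B_{8^lr_x}(x)$ in $B_{6\cdot8^lr_x}(x)$ for $0\leq l\leq n$. By Lemma \ref{lem:glue}, $Q=P^{n+1}$ works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:identity}]
The case of small displacement is Proposition \ref{pro:uniform} with $S=X$, where $c$ is chosen so that $Q$ divides $t^c(t^c-1)^c$.

Suppose the case of bounded diameter fails. Then there are $X_i\in\A_n$ with $\diam X_i\leq D$, and $(1+1/i)$-Lipschitz maps $f_i:X_i\to X_i$ such that $P_i(f_i)\neq0$ on $H_*(X_i)$. Pass to a convergent subsequence and apply (G$_0$) with $K_i=X_i$ and $R=D$. We obtain $P\in\cP$ with $P(f_i)=0$ on $H_*(X_i)$ for infinitely many $i$. This is impossible, as $P$ divides $P_i$ for large $i$.
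\end{proof}

\begin{Rem}\label{rem:coefficients}
The universal coefficient sequence is natural. So the square of the polynomial in Theorem \ref{thm:identity} annihilates homology with any coefficients.
\end{Rem}

\section{Small subgroups act nilpotently}\label{sec:small}

Let $\varepsilon_0$ and $Q$ be as in Proposition \ref{pro:uniform}, and fix $c$ such that $Q$ divides $t^c(t^c-1)^c$. Put $\Lambda=1+3/\varepsilon_0$, and let $m=m(n,1)$ be as in Lemma \ref{lem:short}. We write $\gamma_1(N)=N$ and $\gamma_{j+1}(N)=[\gamma_j(N),N]$.

\begin{proof}[Proof of Theorem \ref{thm:small}]
We use induction on $s$. For $s=0$ the group is trivial, and we take $\eta_0=C_0=1$. For $s\geq1$ choose $\eta_s>0$ with
\[ 3(\Lambda+2)^n4^s\eta_s\leq\varepsilon_0,\qquad 2c^m\eta_s\leq\eta_{s-1}. \]
The group $\gamma_s(N)$ is central in $N$. Let $Z$ be its subgroup of $c$-th powers.

\medskip
\noindent\textbf{Claim:} $Z$ acts nilpotently on $H_*(X)$.
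\medskip

Consider the pseudometric $\rho(x,y)=d(Nx,Ny)$, whose balls are $N$-invariant. Put $r=4^s\eta_s$ and $M=cm^s$, and fix $x\in X$. By Lemma \ref{lem:short}, $N$ is generated by at most $m$ elements that move $x$ by at most $\eta_s$. Their left-normed commutators of weight $s$ generate $\gamma_s(N)$. Call them $z_1,\ldots,z_k$, where $k\leq m^s$. Each moves $x$ by at most $r$.

Let $u=(\Lambda+2)^lr$ with $0\leq l\leq n$. Since $z_j$ is central, its displacement function is $N$-invariant. So $z_j$ moves every point of $B^\rho_u(x)$ by at most $r+2u\leq3u$. By Proposition \ref{pro:uniform} with $\ell=3u/\varepsilon_0\leq1$, the operator $Q(z_j)$ kills $B^\rho_u(x)$ in $B^\rho_{\Lambda u}(x)$. As these sets are $N$-invariant, the same is true of $w(z_j^c-1)^c$ for every $w\in\Z[Z]$.

In the commutative ring $\Z[Z]$, the ideal $I(Z)$ is generated by the $k$ elements $z_j^c-1$. Thus $I(Z)^M$ is contained in the ideal generated by the $(z_j^c-1)^c$. Therefore every element of $I(Z)^M$ kills $B^\rho_u(x)$ in $B^\rho_{\Lambda u}(x)$. This last statement no longer involves the generators chosen at $x$, and it holds for every $x\in X$. Lemma \ref{lem:glue} gives $I(Z)^{M(n+1)}H_*(X)=0$, which proves the claim.

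\medskip
Let $N'\leq N$ be the preimage of the subgroup of $c$-th powers in $N/[N,N]$. Its index is at most $c^m$, so it is $\eta_{s-1}$-generated. Because $\gamma_{s+1}(N)$ is trivial, the commutator of weight $s$ defines a multilinear map $(N/[N,N])^s\to\gamma_s(N)$. Hence
\[ A:=\gamma_s(N')\leq Z. \]
So $A$ is central and acts nilpotently on $H_*(X)$.

The group $N'/A$ acts freely on $X/A\in\A_n$. It is discrete, $\eta_{s-1}$-generated, and nilpotent of class $\leq s-1$. By induction, it has a subgroup $N''/A$ of index $\leq C_{s-1}$ acting nilpotently on $H_*(X/A)$. By Lemma \ref{lem:ascent}, $N''$ acts nilpotently on $H_*(X)$. We may take $C_s=c^mC_{s-1}$.
\end{proof}

\begin{Cor}\label{cor:characteristic}
There are $\eta_*,C_*>0$, depending only on $n$, with the following property. Let $X\in\A_n$ have universal cover $\tilde X$, and let $\Gamma'\leq\pi_1(X)$ be $\eta_*$-generated as a group of isometries of $\tilde X$. Then $\Gamma'$ has a characteristic subgroup $N$ of index $\leq C_*$ such that $\tilde X/N$ is a nilpotent space.
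\end{Cor}

\begin{proof}
Let $\eta_*=\min\{\varepsilon_M,\eta_n/2C_M\}$. By Theorem \ref{thm:margulis}, $\Gamma'$ has a nilpotent subgroup $N_1$ of class $\leq n$ and index $\leq C_M$, and $N_1$ is $\eta_n$-generated. By Theorem \ref{thm:small}, a subgroup $N_2\leq N_1$ of index $\leq C_n$ acts nilpotently on $H_*(\tilde X)$.

Let $N\leq N_2$ be the intersection of all subgroups of $\Gamma'$ of index $\leq C_MC_n$. Its index is bounded in terms of $n$, because $\Gamma'$ has at most $m$ generators by Lemma \ref{lem:short}. Theorem \ref{thm:hmr} shows that $\tilde X/N$ is nilpotent.
\end{proof}

\section{Nilpotent covers and isometry groups}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
The group $\pi_1(X)$ is $(2\diam X)$-generated. So Corollary \ref{cor:characteristic} applies with $\Gamma'=\pi_1(X)$ when $\diam X\leq\eta_*/2$.
\end{proof}

The next proof uses a construction of normal subgroups that goes back to \cite{FY92}.

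\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Enumerate the finitely presented groups up to isomorphism. If the theorem fails, there are $X_i\in\A_n$ with $\diam X_i\leq D$ such that none of the first $i$ groups is the deck group of a nilpotent normal cover of $X_i$. Put $\Gamma_i=\pi_1(X_i)$. After passing to a subsequence,
\[ (\tilde X_i,\Gamma_i,p_i)\xrightarrow{eGH}(Y,G,y), \]
where $G$ is a Lie group with identity component $G_0$. For $\eta>0$ let
\[ W_i(\eta):=\{g\in\Gamma_i\mid d(gx,x)\leq\eta\text{ for all }x\in B_{1/\eta}(p_i)\}, \]
and define $W(\eta)\subset G$ in the same way. The sets $W(\eta)$ form a basis of identity neighborhoods. Fix $\eta\leq\eta_*$ so small that $W(\eta)\subset G_0$, $1/\eta>D$ and $2C_*\eta<D$. Let $\Gamma_i'=\langle W_i(\eta)\rangle$.

For every $\eta'\in(0,\eta]$ we have $\Gamma_i'=\langle W_i(\eta')\rangle$ for large $i$. Otherwise some elements $g_i\in W_i(\eta)\setminus\langle W_i(\eta')\rangle$ would subconverge to an element $g\in G_0$. Write $g=h_1\cdots h_k$ with $h_j\in W(\eta'/2)$, and approximate $h_j$ by $h_{j,i}\in W_i(\eta')$. Then $g_i^{-1}h_{1,i}\cdots h_{k,i}$ converges to the identity, so it eventually lies in $W_i(\eta')$. This is a contradiction.

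The set $S_i=\{g\in\Gamma_i\mid d(gp_i,p_i)<4D\}$ generates $\Gamma_i$. Its elements conjugate $W_i(\eta')$ into $W_i(\eta)$ if $1/\eta'\geq1/\eta+4D$. Hence $\Gamma_i'$ is normal for large $i$. Its generators move every point of $\overline B_D(p_i)$ by at most $\eta$, and the translates of this ball cover $\tilde X_i$. So $\Gamma'_i$ is $\eta$-generated.

Let $N_i\leq\Gamma_i'$ be given by Corollary \ref{cor:characteristic}. It is normal in $\Gamma_i$, it is generated by elements of $S_i$, and $\tilde X_i/N_i$ is nilpotent.

The number of cosets of $\Gamma_i'$ that meet $S_i$ is bounded independently of $i$. Indeed, sequences in $S_i$ subconverge, and two sequences with the same limit eventually differ by an element of $W_i(\eta)$. Therefore the image $\overline S_i$ of $S_i$ in $\Gamma_i/N_i$ has bounded cardinality.

Since $\tilde X_i$ is simply connected, $\Gamma_i$ is presented by the generators $S_i$ and the relations $gh=k$ that hold among them \cite[Theorem I.8.10]{BH}. As $N_i$ is generated by elements of $S_i$, the quotient $\Gamma_i/N_i$ is presented in the same way by $\overline S_i$. So the groups $\Gamma_i/N_i$ belong to a fixed finite set of finitely presented groups. This contradicts the choice of $X_i$.
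\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Let $G=\iso(X)$. Its action on homology factors through the finite group $\Gamma=G/G_0$. All bounds below depend only on $n$ and $D$.

First, $\Gamma$ has a bounded number of generators. The stabilizer $G_p$ of a regular point $p$ acts faithfully on the tangent space at $p$, so it is a closed subgroup of $O(n)$. Some finite subgroup of $G_p$ meets all of its components \cite[Lemme 5.11]{BS}. By Jordan's theorem, this finite subgroup has a bounded number of generators. Now apply Lemma \ref{lem:short} with $H=G_0G_p$.

Let $q$ be a prime. The dimension of $H_*(X;\overline\F_q)$ is at most a constant $\beta$ independent of $q$. By Theorem \ref{thm:identity} and Remark \ref{rem:coefficients}, all eigenvalues of elements of $\Gamma$ on this space are $c$-th roots of unity.

We use Burnside's trace argument on a composition factor $V$ of dimension $e$. The image of $\Gamma$ spans $\operatorname{End}(V)$, so it contains a basis $g_1,\ldots,g_{e^2}$. An element $g$ of the image is determined by the traces of the products $gg_j$, and each trace takes at most $c^e$ values. So the image has order at most $c^{e^3}$. It follows that a subgroup of $\Gamma$ of index at most $c^{\beta^3}$ acts trivially on all composition factors, and hence nilpotently on $H_*(X;\F_q)$.

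Let $\Gamma_1$ be the intersection of all subgroups of $\Gamma$ of index at most $c^{\beta^3}$. It is normal, has bounded index, and acts nilpotently on $H_*(X;\F_q)$ for every $q$.

Put $L=H_*(X;\Z)$, with torsion subgroup $T$. As $L/qL$ embeds in $H_*(X;\F_q)$, the group $\Gamma_1$ acts nilpotently on $L/qL$. This action is trivial when $q$ does not divide $|\Gamma_1|$, so $\Gamma_1$ acts trivially on $L/T$. Finally, $T/qT$ embeds in $L/qL$ and surjects equivariantly onto each $q^jT/q^{j+1}T$. So $\Gamma_1$ acts nilpotently on the finite group $T$, and hence on $L$.
\end{proof}

\section{Twisted homology and localization}\label{sec:app-proofs}

\begin{proof}[Proof of Corollary \ref{cor:twisted}]
Let $\hat X\to X$ be the cover corresponding to $\ker\chi$, with abelian deck group $A$. This group is generated by elements that move a base point by at most $2\diam X$. Being central, they move every point by at most $4\diam X$. Let $c$ be the constant from the second case of Theorem \ref{thm:identity}. Since $\chi^c\neq1$, one of these generators $g$ has $\chi(g)^c\neq1$.

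If $\varepsilon$ is small, Remark \ref{rem:coefficients} gives $(g^c-1)^{2c}=0$ on $V_k=H_k(\hat X;\F)$. So on $V_k\otimes\F_\chi$ the element $g^c$ satisfies $(g^c-\chi(g)^c)^{2c}=0$, and $g^c-1$ is invertible. On the other hand, $g$ acts trivially on $H_j(A;V_k\otimes\F_\chi)$ because it is central. These groups therefore vanish. They form the $E^2$ page of a spectral sequence converging to $H_*(X;\F_\chi)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
The space $X'$ is nilpotent and has finitely generated homology, so its homotopy groups are finitely generated \cite[II.2.16]{HMR}. The same then holds for $X$.

Suppose $N=\pi_1(X')$ has order $k$. The augmentation ideal of $\Z[1/k][N]$ is idempotent, so the nilpotent action of $N$ on $H_*(\tilde X;\Z[1/k])$ is trivial. The transfer identifies the $N$-invariants with $H_*(X';\Z[1/k])$, which gives the isomorphism.
\end{proof}

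\end{document}
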